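\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbf{b}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\parent}{\mathrm{p}}
\newcommand{\Cut}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Optimal Transport in Low Dimensional Metrics in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in a metric space of constant doubling dimension $\dim$, the earth mover's distance can be $(1+\eps)$-approximated in linear time once a net-tree is available. The algorithm outputs a transportation plan and a Lipschitz function that certifies its quality. Including the construction of the tree, the expected running time is $O(n\log n+n/\eps^{O(\dim)})$, regardless of the spread and of the masses. We prove that both terms are necessary when the metric is given by a distance oracle. For points of a polynomial size grid in $\R^d$, the algorithm is deterministic and takes $O(n/\eps^{O(d)})$ time. We give applications to bipartite matching, unbalanced transport and Lipschitz regression.
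\end{abstract}

\section{Introduction}

Data is often accessible only through distances, and the cost of computing with it then depends on how complicated the metric is. A standard measure of this is the \emph{doubling dimension}: the least number $\dim$ such that every ball is contained in $2^{\dim}$ balls of half its radius. Har-Peled and Mendel \cite{HM} showed that when $\dim$ is constant, a hierarchy of nets, the \emph{net-tree}, can be built in $O(n\log n)$ expected time. From it they obtained well-separated pair decompositions and $(1+\eps)$-spanners in $O(n\log n+n/\eps^{O(\dim)})$ time, and they asked which other Euclidean problems and techniques carry over. Tight bounds for approximate minimum spanning trees in this setting were recently given in \cite{HHSY}.

In those problems each decision can be made by looking at a few nearby points at one scale. This is not so for \emph{optimal transport}, where we are given two distributions of mass and must move one onto the other as cheaply as possible. The optimal cost is called the earth mover's distance, and for unit masses the task is minimum cost bipartite matching. Here the right choice for a short edge may depend on a surplus of mass that is very far away.

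The running time for this problem in $\R^d$ has been lowered many times. After the $(1+\eps)$-approximation of Varadarajan and Agarwal \cite{VA}, which takes roughly $n^{3/2}$ time, Indyk \cite{Indyk} estimated the cost within a constant factor in near linear time. Sharathkumar and Agarwal \cite{SA} obtained a near linear time approximation scheme for matching. For general masses, Andoni et al.\ \cite{ANOY} approximated the cost in $n^{1+o(1)}$ time. Khesin, Nikolov and Paramonov \cite{KNP} gave a near linear time scheme based on Sherman's preconditioning method \cite{Sherman}. Fox and Lu \cite{FL} gave a deterministic scheme that does not depend on the spread and takes $O(n\log^5 n\log\log n)$ time for fixed $\eps$.

The fastest scheme we know of is the Monte Carlo algorithm of Agarwal, Raghvendra, Shirzadian and Yao \cite{ARSY}. For fixed $\eps$ and polynomially bounded spread, it takes $n\log n\,(\log\log n)^{O(d)}$ time. In doubling metrics, one can run a general transshipment algorithm \cite{Li,RGHZL} on a spanner, at the price of several logarithmic factors.

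The preconditioning method has a built-in reason for such factors. It estimates the transport cost by the $\ell_1$ norm of a linear image, and its number of iterations grows with the distortion of that estimate. This distortion is unbounded already for the planar grid \cite{NS,GO}.

\paragraph{Our results.}
We determine the complexity of approximate transport in doubling metrics, up to the constant in the exponent of $\eps$. Throughout, $\dim$ is regarded as a constant. Multiplicative constants may depend on it, while constants in exponents are absolute.

\paragraph{Transport in doubling metrics.}
In Section~\ref{sec:main} we compute a $(1+\eps)$-approximate plan, with a dual certificate, in $O(n\log n+n/\eps^{O(\dim)})$ expected time. The first term and all the randomness are spent on the net-tree. Each further instance on the same points takes linear time.

\paragraph{Linear time in $\R^d$.}
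For points with polynomially bounded integer coordinates, a quadtree replaces the net-tree. The whole algorithm is then deterministic and takes $O(n/\eps^{O(d)})$ time. To our knowledge, no linear time approximation scheme was known even in the plane.

\paragraph{Applications.}
In Section~\ref{sec:app} we obtain, for fixed $\eps$, bipartite matching in $O(n\log n)$ time. Given the tree, we also obtain linear time algorithms for transport with disposal costs and for least squares regression by Lipschitz functions.

\paragraph{Lower bounds.}
In Section~\ref{sec:lower} we show that $\Omega(n\log n)$ distance queries are needed even in doubling dimension one, and that $n/\eps^{\Omega(\dim)}$ queries are needed as well.

\paragraph{Techniques.}
We choose $\delta n$ \emph{portals} that cut the remaining points into pieces whose size does not depend on $n$. Each piece proposes how much mass to hand to each of its portals. The resulting instance on the portals is solved recursively, and the pieces revise their proposals according to its dual solution.

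The main point, Lemma~\ref{lem:boost}, is that $O(\eps^{-4}\log s)$ rounds suffice, where $s$ is the size of a piece. A piece never needs to move far from its cheapest proposal, because traffic that merely crosses it can be left to the recursive call. The number of rounds can therefore be made much smaller than $1/\delta$. The work then decreases geometrically with the depth of the recursion, so deeper levels can afford higher accuracy, and the errors are summable.

Several ingredients are known. The shape of the recursion is that of a multigrid W-cycle \cite{Brandt}. Recursions of this kind were used for planar Laplacians \cite{KM} and for maximum flow \cite{Peng}. Coordinating local problems through prices goes back to Dantzig and Wolfe \cite{DW}, and multiplicative weights were used to boost transshipment solvers in \cite{Sherman,Zuzic}. Our cuts combine sparse rings \cite{HM,AH} with portals \cite{Arora,Talwar}.

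\section{Preliminaries}

Let $Q$ be a finite set with metric $d$, and let $\Ball(x,r)$ be the closed ball of radius $r$ around $x$. A \emph{demand} is a vector $\mu\in\R^Q$ whose entries sum to zero. A \emph{flow} $f$ is a list of arcs $(x,y)$ with positive amounts. Its cost is the sum of the amounts times the distances, and $\partial f(x)$ is the amount leaving $x$ minus the amount entering $x$. A \emph{plan} is a flow in which no point has both an entering and a leaving arc. A \emph{potential} is a $1$-Lipschitz function $\varphi:Q\to\R$.

By linear programming duality,
\[
\|\mu\| := \min_{\partial f=\mu}\cost(f)=\max_{\varphi\text{ a potential}}\ip{\varphi}{\mu}.
\]
This is a norm. By the triangle inequality, the minimum is attained by a plan that uses only the support of $\mu$. The earth mover's distance between two distributions is the norm of their difference. We extend vectors by zero without comment.

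\begin{defn}
An \emph{$\alpha$-solver} for $Q$ is an algorithm that, given a demand $\mu$, returns a flow $f$ with $\partial f=\mu$ and a potential $\varphi$ such that $\cost(f)\le\alpha\ip{\varphi}{\mu}$.
\end{defn}

\subsection{Hierarchy of Scales}

We isolate the properties of the net-tree that we need.

\begin{defn}
A \emph{scale tree} for $Q$ is a rooted tree with leaf set $Q$, whose internal nodes have at least two children. Let $Q_v$ be the set of leaves below a node $v$. Each node has a representative $\rep_v\in Q_v$ and a radius $r_v\ge\mathrm{diam}(Q_v)$. Leaves have radius $0$, and $r_v\le r_{\parent(v)}/2$, where $\parent(v)$ is the parent of $v$. For $r>0$ let
\[
\Cut(r)=\{v : r_v\le r<r_{\parent(v)}\},
\]
where the parent of the root is given radius $\infty$. We require the following \emph{packing property}, for an absolute constant $a$. For $R\ge r$, every ball of radius $R$ meets $O((R/r)^{a\dim})$ of the sets $Q_v$ with $v\in\Cut(r)$. The tree comes with a list of its nodes sorted by radius.
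\end{defn}

The sets $Q_v$ with $v\in\Cut(r)$ partition $Q$. The children of $v$ belong to $\Cut(r_v/2)$, so every node has $O(1)$ children.

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item[(i)] A scale tree for an $n$-point metric of doubling dimension $\dim$ can be built in $O(n\log n)$ expected time.
\item[(ii)] For $n$ points of $\R^d$ with integer coordinates bounded by $n^{O(1)}$, a scale tree with $\dim=d$ can be built in $O(n)$ time.
\item[(iii)] From a scale tree for $Q$, one for any nonempty $Z\subseteq Q$, with the same packing constants, is obtained in $O(|Q|)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Within this time bound, \cite{HM} constructs a tree with integer levels $\ell(v)<\ell(\parent(v))$ (the leaves have level $-\infty$) such that
\[
Q\cap\Ball\bigl(\rep_v,\,0.3\cdot 11^{\ell(\parent(v))-1}\bigr)\subseteq Q_v\subseteq\Ball\bigl(\rep_v,\,2.2\cdot 11^{\ell(v)}\bigr).
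\]
Set $r_v=4.4\cdot 11^{\ell(v)}$. The representatives of $\Cut(r)$ are $r/162$-separated, which gives the packing property.

(ii) Use the compressed quadtree, which takes $O(n)$ time to build for such inputs \cite{Chan}. For an internal node $v$, let $r_v$ be the diameter of the smallest dyadic cube containing $Q_v$. Distinct nodes of $\Cut(r)$ lie in distinct dyadic cubes of diameter in $(r/2,r]$, which gives the packing property. There are $O(\log n)$ distinct radii, so bucket sort applies.

(iii) Delete the subtrees that miss $Z$, splice out the nodes with one child, and choose new representatives. Keep the radii and their order. Each node of the new $\Cut(r)$ descends from a node of the old $\Cut(r)$. Two of them cannot descend from the same old node, because their lowest common ancestor is retained and has radius greater than $r$.
\end{proof}

For an internal node $v$, let $N(v)=\{u\in\Cut(r_v): d(\rep_u,\rep_v)\le 3r_v\}$. This set has size $O(1)$, and its subtrees contain $\Ball(\rep_v,2r_v)$. The next lemma is the standard well-separated pair construction \cite{CK,HM}. We include the proof to show that it needs only a scale tree.

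\begin{lemma}\label{lem:pairs}
Given a scale tree on $m$ points and $0<\eps\le1$, one can compute all the sets $N(v)$ and a $(1+\eps)$-spanner with $O(m/\eps^{a\dim})$ edges, in $O(m/\eps^{a\dim})$ time.
\end{lemma}

\begin{proof}
Let $\sigma=2+6/\eps$. Explore pairs of nodes, starting with all pairs of siblings. Given a pair $\{u,v\}$ with $r_u\ge r_v$, output the edge $\rep_u\rep_v$ if $d(\rep_u,\rep_v)>\sigma r_u$. Otherwise \emph{split} $u$, that is, explore $\{u',v\}$ for every child $u'$ of $u$.

By induction, both radii of an explored pair are at most the radii of both parents. So when $u$ is split against $v$, either $v$ or its parent is in $\Cut(r_u)$. By packing, each $u$ is split $O(\sigma^{a\dim})$ times. This bounds the time and the number of edges.

Any two distinct points $x,y$ lie below the two nodes $u,v$ of an output pair, say with $r_u\ge r_v$. Then $d(x,y)>(\sigma-2)r_u$. By induction on $d(x,y)$, their distance in the output graph is at most
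\[
2(1+\eps)r_u+d(x,y)+2r_u\le(1+\eps)d(x,y).
\]

Finally, let $u\in N(v)$ with $u\neq v$. Consider an explored pair $\{u',v'\}\ne\{u,v\}$ of ancestors of $u$ and $v$. Its larger radius $r'$ belongs to a proper ancestor and exceeds $r_v$. Since $d(\rep_{u'},\rep_{v'})\le 2r'+3r_v\le\sigma r'$, that ancestor is split. Hence $\{u,v\}$ is explored, and the sets $N(v)$ can be read off the explored pairs.
\end{proof}

\subsection{The Computational Model}

Distance queries and arithmetic operations on real numbers take unit time. We also allow the operations used to build the trees of Lemma~\ref{lem:tree}. A minimum cost flow problem on $s$ nodes can be solved exactly, in primal and dual form, with $s^{O(1)}$ operations \cite{Orlin}.

\subsection{Multiplicative Weights}

We use the following form of \cite[Theorem 2.1]{AHK}. Let $0<\gamma\le1/2$, and let each of $M$ experts start with weight $1$. In round $t$, let $p^t$ be the normalized vector of weights. A loss vector $\lambda^t\in[-1,1]^M$ is then revealed, and it may depend on $p^t$. The weight of expert $i$ is multiplied by $1-\gamma\lambda^t_i$. Then, for every probability vector $p$,
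\begin{equation}\label{eq:mw}
\frac1T\sum_{t=1}^T\ip{\lambda^t}{p^t-p}\le\gamma+\frac{\ln M}{\gamma T}.
\end{equation}

\section{Computing Divisions Efficiently}

\begin{defn}
An \emph{$(\eps,s)$-division} of $Q$ consists of a nonempty set $Z\subseteq Q$ of \emph{portals}, a partition of $Q\setminus Z$ into \emph{pieces}, and a nonempty set $Z_U\subseteq Z$ for each piece $U$. We require $|U\cup Z_U|\le s$ and the following.
\begin{quote}
\textbf{Gluing property:} A function on $Q$ that is $1$-Lipschitz on $Z$ and on each set $U\cup Z_U$ is $(1+\eps)$-Lipschitz on $Q$.
\end{quote}
\end{defn}

\begin{lemma}\label{lem:div}
For $0<\eps,\delta\le1/2$ there is a number $s=O((\eps\delta)^{-O(\dim)})$ with the following property. Given a scale tree for a set $Q$ of $m\ge s$ points, one can compute in $O(sm)$ time an $(\eps,s)$-division with at most $\delta m$ portals.
\end{lemma}

\begin{proof}
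We obtain the gluing property with $1+4\eps$, which suffices after rescaling $\eps$. For a large constant $C$, set
\[
J=\lceil C/\delta\rceil,\qquad L=\bigl\lceil (C/\delta)(J/\eps)^{a\dim}\bigr\rceil .
\]
We will have $s\ge L$, so $m\ge L$.

\medskip\noindent\textbf{Marking.}
Going up the tree, let $t(v)$ be $1$ plus the sum of $t(u)$ over the unmarked children $u$ of $v$. Mark $v$ if $t(v)\ge L$ or if $v$ is the root. Thus $t(v)$ counts the nodes reached from $v$ by descending without entering a marked node, and $t(v)=O(L)$ for all $v$. No leaf is marked, and at most $2m/L+1\le 3m/L$ nodes are marked.

\medskip\noindent\textbf{Cutting.}
Initially all points are \emph{live}. We process the marked nodes in order of non-decreasing radius. After $v$ is processed, no point of $Q_v$ will be live.

To process $v$, let $r=r_v$. Descend from each $u\in N(v)$ without entering its marked proper descendants. Those descendants have radius less than $r$, so their points are no longer live. This search takes $O(L)$ time and finds all live points of $\Ball(\rep_v,2r)$. In particular, there are $O(L)$ such points.

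Divide $(r,2r]$ into $J$ equal intervals. Choose one, $(\rho,\rho+r/J]$, that contains $d(\rep_v,x)$ for only $O(L/J)$ live points $x$. Put these points in $Z$. The live points of $\Ball(\rep_v,\rho)$ form a new piece. All these points cease to be live, and they include the live points of $Q_v$.

For $x$ in the new piece, let $\pi(x)$ be the representative of its ancestor in $\Cut(\eps r/J)$. This ancestor is met during the search. Put $\pi(x)$ in $Z$. By packing, this adds $O((J/\eps)^{a\dim})$ points. A point $y$ that is still live is at distance at least $r/J$ from the new piece. Therefore
\begin{equation}\label{eq:portal}
d(x,\pi(x))\le\eps\, d(x,y)\qquad\text{whenever $y$ belongs to a later piece than $x$.}
\end{equation}

The root is processed last, so no point remains live. The number of portals so far is
\[
\frac{3m}{L}\cdot O\bigl(L/J+(J/\eps)^{a\dim}\bigr)=O(\delta m/C),
\]
which is at most $\delta m/2$ if $C$ is large enough.

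\medskip\noindent\textbf{Assigning portals to pieces.}
Let $H$ be the spanner of Lemma~\ref{lem:pairs}. It has at most $Am$ edges, where $A=O(\eps^{-a\dim})$. Add to $Z$ the points of degree greater than $4A/\delta$ in $H$; there are at most $\delta m/2$ of them. Then remove all portals from the pieces, and discard the empty pieces.

For each piece $U$ and each $x\in U$, put $\pi(x)$ in $Z_U$. For each edge $xy$ of $H$ with $x\in U$ and $y\notin U$, put $y$ in $Z_U$ if $y\in Z$, and put $\pi(y)$ in $Z_U$ otherwise. Then $|U\cup Z_U|=O(LA/\delta)$. This determines $s$, and the total time is $O(sm)$.

\medskip\noindent\textbf{The gluing property.}
Let $\varphi$ be $1$-Lipschitz on $Z$ and on each $U\cup Z_U$, and let $xy$ be an edge of $H$. If $x$ or $y$ is a portal, or both lie in one piece, then $|\varphi(x)-\varphi(y)|\le d(x,y)$. Otherwise, say that $x\in U$ and that $y$ lies in a later piece $U'$. Then $\pi(x)\in Z_U\cap Z_{U'}$, and \eqref{eq:portal} gives
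\[
|\varphi(x)-\varphi(y)|\le d(x,\pi(x))+d(\pi(x),y)\le(1+2\eps)d(x,y).
\]
Summing along shortest paths of $H$, we see that $\varphi$ has Lipschitz constant at most $(1+\eps)(1+2\eps)\le1+4\eps$.
\end{proof}

\section{From the Portals to All Points}

The following lemma holds in every metric space. Its number of rounds depends only logarithmically on the size of a piece, and not at all on $|Q|$.

\begin{lemma}\label{lem:boost}
Let $0<\eps\le1/3$ and $s\ge2$. Suppose we are given an $(\eps,s)$-division of $Q$ and an $\alpha$-solver for its portal set $Z$. Then there is an $e^{4\eps}\alpha$-solver for $Q$ that makes
\[
T=\lceil128\,\eps^{-4}\ln s\rceil
\]
calls to the given solver and performs $O(T|Q|s^{O(1)})$ other operations. In the flow it returns, no point outside $Z$ has both an entering and a leaving arc.
\end{lemma}

\begin{proof}
Let $\mu$ be a demand, and let $\mu_Z$ and $\mu_U$ be its restrictions to $Z$ and to a piece $U$. A \emph{proposal} of $U$ is a vector $b\in\R^{Z_U}$ with the same sum as $\mu_U$. Its local cost is $c_U(b)=\|\mu_U-b\|$. Let $b_U^0$ be a proposal of minimum local cost, and set
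\[
w_U=c_U(b_U^0),\qquad \rho_U=2w_U/\eps .
\]
The \emph{experts} of $U$ are the zero vector and the vectors
\[
\rho_U\,\frac{\mathbf 1_z-\mathbf 1_{z'}}{d(z,z')}\qquad(z,z'\in Z_U,\ z\ne z').
\]
There are at most $s^2$ of them. Their convex hull is exactly the set of demands on $Z_U$ of norm at most $\rho_U$.

\medskip\noindent\textbf{The algorithm.}
Every piece runs its own copy of multiplicative weights, with $\gamma=\eps^2/8$. Round $t=1,\dots,T$ consists of the following steps.
\begin{enumerate}
\item Each piece proposes $b_U^t$, which is $b_U^0$ plus the weighted average of its experts. It computes an optimal plan $g_U^t$ and an optimal potential $\chi_U^t$ on $U\cup Z_U$ for the demand $\mu_U-b_U^t$.
\item Call the given solver on the demand $\nu^t=\mu_Z+\sum_U b_U^t$. Let $f^t$ and $\varphi^t$ be its output, and set
\[
A_t=\sum_U c_U(b_U^t)+\ip{\varphi^t}{\nu^t}.
\]
\item Each expert $e$ of $U$ incurs the loss $\ip{\varphi^t-\chi_U^t}{e}/(2\rho_U)$. This lies in $[-1,1]$, since both functions are $1$-Lipschitz on $Z_U$. If $\rho_U=0$, all losses are taken to be zero.
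\end{enumerate}
The output flow is $f=f^t+\sum_U g_U^t$, for a round $t$ that minimizes $A_t$.

To get the potential, let $\bar\varphi=\frac1T\sum_t\varphi^t$ and $\psi=(1-\eps)\bar\varphi$. For each piece, compute a function $\chi_U$ that maximizes $\ip{\chi}{\mu_U}$ among the potentials $\chi$ on $U\cup Z_U$ that agree with $\psi$ on $Z_U$. Such potentials exist, because $\psi$ is $1$-Lipschitz. Let $\varphi$ equal $\psi$ on $Z$ and $\chi_U$ on each $U$. The output is $\varphi/(1+\eps)$, which is a potential by the gluing property.

Every local computation, including those of $b_U^0$ and $\chi_U$, is a minimum cost flow problem on at most $s$ nodes, or the dual of one. For these last two, contract $Z_U$ to a single node; for $\chi_U$, first adjust the arc costs by $\psi$. This gives the bound on the running time.

\medskip\noindent\textbf{The cost of the flow.}
Let $\bar A=\frac1T\sum_tA_t$. The guarantee of the given solver is $0\le\cost(f^t)\le\alpha\ip{\varphi^t}{\nu^t}$. Hence
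\begin{equation}\label{eq:primal}
\cost(f)\le\alpha\bar A\qquad\text{and}\qquad\sum_U w_U\le\bar A .
\end{equation}
Also $\partial f=\nu^t+\sum_U(\mu_U-b_U^t)=\mu$. A point of $U$ is incident only to arcs of the plan $g_U^t$, which proves the last assertion of the lemma.

\medskip\noindent\textbf{The best proposal is close to the cheapest one.}
By linear programming duality,
\begin{equation}\label{eq:dual}
\ip{\chi_U}{\mu_U}=\min_b\bigl(c_U(b)+\ip{\psi}{b}\bigr),
\end{equation}
where $b$ ranges over all proposals of $U$. Let $b_U^*$ attain the minimum, and put $\Delta=\|b_U^*-b_U^0\|$. The triangle inequality gives $c_U(b_U^*)\ge\Delta-w_U$. On the other hand, comparing $b_U^*$ with $b_U^0$ gives
\[
c_U(b_U^*)\le w_U+\ip{\psi}{b_U^0-b_U^*}\le w_U+(1-\eps)\Delta .
\]
Thus $\Delta\le2w_U/\eps=\rho_U$, so $b_U^*-b_U^0$ is a convex combination of the experts of $U$.

\medskip\noindent\textbf{The value of the potential.}
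We have $c_U(b)\ge\ip{\chi_U^t}{\mu_U-b}$ for every proposal $b$, with equality for $b=b_U^t$. Therefore
\[
\bigl(c_U(b_U^t)+\ip{\varphi^t}{b_U^t}\bigr)-\bigl(c_U(b_U^*)+\ip{\varphi^t}{b_U^*}\bigr)
\le\ip{\varphi^t-\chi_U^t}{b_U^t-b_U^*}.
\]
By \eqref{eq:mw}, the average of the right side over $t$ is at most
\[
2\rho_U\Bigl(\gamma+\frac{2\ln s}{\gamma T}\Bigr)\le2\rho_U\cdot\frac{\eps^2}{4}=\eps w_U .
\]
Sum over the pieces, add $\ip{\bar\varphi}{\mu_Z}$, and use $\sum_Uw_U\le\bar A$. This gives
\[
(1-\eps)\bar A\le\ip{\bar\varphi}{\mu_Z}+\sum_U\bigl(c_U(b_U^*)+\ip{\bar\varphi}{b_U^*}\bigr).
\]
Now multiply by $1-\eps$. Since $c_U\ge0$, \eqref{eq:dual} yields
\[
(1-\eps)^2\bar A\le\ip{\psi}{\mu_Z}+\sum_U\bigl(c_U(b_U^*)+\ip{\psi}{b_U^*}\bigr)=\ip{\varphi}{\mu}.
\]
Together with \eqref{eq:primal}, this shows that the output has ratio at most $\alpha(1+\eps)/(1-\eps)^2\le e^{4\eps}\alpha$.
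\end{proof}

\section{Transport in Linear Time}\label{sec:main}

In this section we prove the following.

\begin{theorem}\label{thm:linear}
Given a scale tree for a set $P$ of $n$ points, a demand $\mu$ on $P$, and $0<\eps\le1$, one can compute a plan $f$ with $\partial f=\mu$ and a potential $\varphi$ such that
\[
\ip{\varphi}{\mu}\le\|\mu\|\le\cost(f)\le(1+\eps)\ip{\varphi}{\mu}.
\]
The algorithm is deterministic and takes $O(n/\eps^{O(\dim)})$ time.
\end{theorem}

In Section~\ref{sec:rec} we build a linear time solver. In Section~\ref{sec:plan} we turn its flow into a plan.

\subsection{The Recursion}\label{sec:rec}

Let $c>0$ be a small constant, chosen below. Set
\[
\eps_j=2^{-j}\eps/32,\qquad\delta_j=c\,\eps_j^5 .
\]
Let $s_j$ be the number given by Lemma~\ref{lem:div} for $\eps_j$ and $\delta_j$, and let $T_j=\lceil128\,\eps_j^{-4}\ln s_j\rceil$.

Start with $P_0=P$. As long as $|P_j|\ge s_j$, compute an $(\eps_j,s_j)$-division of $P_j$ with at most $\delta_j|P_j|$ portals. Let $P_{j+1}$ be its portal set, and obtain a scale tree for $P_{j+1}$ from Lemma~\ref{lem:tree}(iii). These divisions are computed only once.

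On the last set we use an exact solver. Applying Lemma~\ref{lem:boost} from the last set back to the first, we get an $\alpha_j$-solver for each $P_j$, with
\[
\alpha_j=\exp\Bigl(4\sum_{i\ge j}\eps_i\Bigr)=e^{8\eps_j}.
\]

Apart from its recursive calls, one call at level $j$ takes
\[
O\bigl(T_j|P_j|s_j^{O(1)}\bigr)=O\bigl(|P_j|\,(2^j/\eps)^{a'\dim}\bigr)
\]
time. Here $a'$ is an absolute constant, and $c$ affects only the constant factor. The same bound holds for building the division of $P_j$. Next,
\[
T_j\delta_j=O\Bigl(c\,\eps_j\log\frac1{c\,\eps_j}\Bigr),
\]
which tends to zero with $c$, uniformly in $j$ and $\eps$. So we can fix $c$ such that $T_j\delta_j\le\kappa:=2^{-a'\dim-1}$ for all $j$.

One call at level $0$ causes $T_0\cdots T_{j-1}$ calls at level $j$, and $|P_j|\le\delta_0\cdots\delta_{j-1}\,n$. The total work at level $j$ is therefore
\begin{equation}\label{eq:work}
O\bigl(\kappa^j\,n\,(2^j/\eps)^{a'\dim}\bigr)=O\bigl(2^{-j}\,n/\eps^{a'\dim}\bigr).
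\end{equation}
The sum over $j$ is $O(n/\eps^{a'\dim})$. The same estimate shows that a single call at level $j$, including all its recursive calls, takes $O(2^{-j}n/\eps^{a'\dim})$ time.

\subsection{From a Flow to a Plan}\label{sec:plan}

Given a demand $\mu$ on $P_j$, let $f_j$ be the flow returned by the solver of level $j$. We construct a plan for $\mu$ of cost at most $\cost(f_j)\prod_{i>j}\alpha_i$. At the last level, the exact solver returns a plan.

At any other level, write $Z=P_{j+1}$. Let $g$ consist of the arcs of $f_j$ that have an endpoint outside $Z$. Then $\nu=\mu-\partial g$ is a demand on $Z$, and
\[
\cost(g)+\|\nu\|\le\cost(f_j).
\]
Recursively compute a plan $h$ for $\nu$. Its cost is at most $\|\nu\|\prod_{i>j}\alpha_i$. So $g+h$ routes $\mu$ within the required cost. By Lemma~\ref{lem:boost}, only portals can have both entering and leaving arcs in $g+h$.

To \emph{bypass} a portal $z$, repeatedly take arcs $(x,z)$ and $(z,y)$, subtract the smaller of their amounts from both, and add an arc $(x,y)$ with that amount. This increases neither the cost nor the number of arcs, and it takes time proportional to the degree of $z$.

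First bypass the portals with $\nu(z)\ge0$. Their entering arcs come from outside $Z$, and no arc joins two of them. So no new arc is incident to any of them. Then bypass the portals with $\nu(z)<0$. Their leaving arcs end outside $Z$, and again no arc joins two of them. A bypass never gives a point an arc in a direction it did not already have. The result is therefore a plan, and both phases take time linear in the number of arcs.

This procedure makes one solver call at each level. By \eqref{eq:work}, that call and the bypassing at level $j$ take $O(2^{-j}n/\eps^{a'\dim})$ time. Let $\varphi$ be the potential returned at level $0$. The final plan costs at most
\[
\ip{\varphi}{\mu}\prod_{j\ge0}\alpha_j\le e^{16\eps_0}\ip{\varphi}{\mu}=e^{\eps/2}\ip{\varphi}{\mu}\le(1+\eps)\ip{\varphi}{\mu}.
\]
This proves Theorem~\ref{thm:linear}. Combining it with Lemma~\ref{lem:tree} gives our main result.

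\begin{theorem}\label{thm:main}
For any demand on an $n$-point metric space of doubling dimension $\dim$, a $(1+\eps)$-approximate plan and a potential certifying it can be computed in $O(n\log n+n/\eps^{O(\dim)})$ expected time. For points of $\R^d$ with integer coordinates bounded by $n^{O(1)}$, they can be computed deterministically in $O(n/\eps^{O(d)})$ time.
\end{theorem}

\section{Applications}\label{sec:app}

\subsection{Bipartite Matching}

\begin{corollary}
Given $n$ red and $n$ blue points in a metric of doubling dimension $\dim$, a perfect red--blue matching of cost at most $1+\eps$ times the minimum can be computed in $O(\eps^{-O(\dim)}n\log n)$ expected time.
\end{corollary}

\begin{proof}
The plan of Theorem~\ref{thm:main} is a fractional perfect matching with $m=O(n/\eps^{O(\dim)})$ arcs. A fractional flow with integral demands can be rounded to an integral one of no greater cost in $O(m\log n)$ time \cite{KP}.
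\end{proof}

\subsection{Unbalanced Transport}

Suppose that mass may be created or discarded at a point $x$ at a price of $q(x)>0$ per unit, where $q$ is $1$-Lipschitz. This is transport on $P\cup\{\bot\}$ in the metric
\[
d'(x,\bot)=q(x),\qquad d'(x,y)=\min\{d(x,y),\,q(x)+q(y)\}.
\]
The metric $d'$ need not be doubling. When $P$ is planar and $q$ is the distance to the diagonal, the optimal cost is the $1$-Wasserstein distance between persistence diagrams.

\begin{corollary}\label{cor:unbalanced}
Given a scale tree for $(P,d)$, the conclusion of Theorem~\ref{thm:linear} holds for demands on $(P\cup\{\bot\},d')$.
\end{corollary}

\begin{proof}
In every division, add $\bot$ to $Z$ and to each $Z_U$. Only the gluing property needs checking. Let $\varphi$ be $1$-Lipschitz for $d'$ on each of the enlarged sets. Since $d'\le d$, it is $(1+\eps)$-Lipschitz for $d$. It also satisfies $|\varphi(x)-\varphi(\bot)|\le q(x)$ for all $x$. So it is $(1+\eps)$-Lipschitz for $d'$.
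\end{proof}

\subsection{Lipschitz Regression}

Regression by Lipschitz functions on doubling metrics was studied in \cite{GKK}. Given labels $y:P\to[-1,1]$, let $E(\varphi)=\frac1n\sum_x(\varphi(x)-y(x))^2$. Let $\mathcal K$ be the set of $1$-Lipschitz functions from $P$ to $[-1,1]$. Other Lipschitz constants are handled by scaling the metric.

\begin{corollary}
Given a scale tree, one can find $\varphi\in\mathcal K$ with $E(\varphi)\le\min_{\mathcal K}E+\eps$ in $O(n/\eps^{O(\dim)})$ time.
\end{corollary}

\begin{proof}
For $q\equiv1$, the set $\mathcal K$ consists of the potentials for $d'$ that vanish at $\bot$. We use the Frank--Wolfe method, starting from $\varphi=0$. The gradient $g=2(\varphi-y)/n$ has $\ell_1$ norm at most $4$. Apply Corollary~\ref{cor:unbalanced} to the demand $-g$, balanced at $\bot$. This gives $\psi\in\mathcal K$ with $\ip{g}{\psi}\le\min_{\mathcal K}\ip{g}{\cdot}+4\eps$. Replace $\varphi$ by $(1-\eps)\varphi+\eps\psi$.

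Let $G=E(\varphi)-\min_{\mathcal K}E$ before this step. By convexity, $\ip{g}{\psi-\varphi}\le-G+4\eps$. So after the step the gap is at most $(1-\eps)G+8\eps^2$. The initial gap is at most $1$, and after $\lceil\eps^{-1}\ln(1/\eps)\rceil$ steps it is at most $9\eps$. Now rescale $\eps$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Consider $N$ red points of mass $+1$ and $N$ blue points of mass $-1$. An algorithm makes at most $K$ distance queries and must output a $(1+\eps)$-approximate plan with probability at least $2/3$.

\begin{theorem}
\begin{enumerate}
\item[(i)] If $\eps\le1$ and $N$ is a power of two, then $K=\Omega(N\log N)$, even in doubling dimension $1$.
\item[(ii)] Let $k\ge1$, $q=\lfloor1/(16\eps)\rfloor$ and $m=q^k$. If $m\ge24$ and $m$ divides $N$, then $K\ge Nm/48$, even in doubling dimension $O(k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $N=2^h$. Label the red points by the strings of $\{0,1\}^h$ in a known way, and label the blue points by a hidden permutation of these strings. Points whose labels differ and have a common prefix of length exactly $i$ are at distance $2^{-i}$. Points with equal labels are at distance $1/(4N^2)$. This is an ultrametric of doubling dimension $1$, and the optimum is $1/(4N)$.

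If some blue point receives at most half its mass from the red point with the same label, the plan costs at least $1/N$. So a $2$-approximate plan determines the permutation. Fix the random bits so that the algorithm succeeds on at least $2/3$ of the permutations.

Regard the $Nh$ bits of the blue labels as unknowns over $\mathbb F_2$. To answer a query, go through the positions of the two labels until the first disagreement. At each position, record the sum of the two bits, unless it follows from the sums recorded earlier. The recorded equations are linearly independent, so there are at most $Nh$ of them. Each query records at most one $1$.

The record, padded with zeros to length $Nh$, determines all the answers and hence the output. Therefore
\[
\tfrac23N!\le\sum_{i\le K}\binom{Nh}{i}.
\]
Since $\log_2N!=(1-o(1))Nh$, this forces $K=\Omega(Nh)$.

(ii) Form $N/m$ groups, and put any two points of groups $i\ne j$ at distance $4|i-j|$. Each group has a red and a blue copy of $\{1,\dots,q\}^k$, each with the metric $\|x-y\|_\infty/q$. Every red point independently picks a uniformly random blue \emph{partner} in its group. It is at distance $1$ from its partner and at distance $1+1/q$ from the other blue points of the group. Distances within a copy lie in $[1/q,1]$, so this is a metric. Its doubling dimension is $O(k)$.

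Let $I$ be the number of blue points that are chosen as partners. Then $\mathbb E I\ge(1-1/e)N$, and the optimum is at most $N(1+1/q)-I/q\le2N$. Let $M$ be the mass that the output sends from red points to their partners, with $M=0$ if the output is infeasible. A feasible plan costs at least $N(1+1/q)-M/q$. So success implies $M\ge I-2\eps qN\ge I-N/8$. Hence
\[
\mathbb EM\ge(1-1/e)N-N/3-N/8\ge N/6 .
\]

We now bound $\mathbb EM$ from above. At most $2K/m$ red points are queried against more than $m/2$ blue points of their group. Each of the first $m/2$ such queries at a red point finds its partner with conditional probability at most $2/m$. So in expectation at most $2K/m$ partners are found by those queries. For every other red point, the partner is conditionally uniform among at least $m/2$ candidates, and the expected contribution to $M$ is at most $2/m$. Thus $4K/m+2N/m\ge N/6$, which gives $K\ge Nm/24-N/2\ge Nm/48$.
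\end{proof}

\section{Concluding Remarks}

Approximate transport in a doubling metric has the same complexity as building a well-separated pair decomposition, up to the constant in the exponent of $\eps$. We made no attempt to optimize that constant. Our bounds count arithmetic operations, and we have not analyzed the precision that they require.

Several questions remain. Our linear time bound is for a fractional plan, and rounding it to a matching costs a logarithmic factor. This is optimal for fixed $\eps$ in the oracle model, but it may be avoidable on a grid. Lemma~\ref{lem:boost} uses both the triangle inequality and the symmetry of the norm. For this reason it does not cover costs $d(x,y)^p$ with $p>1$, or assignments in which some capacity is left unused. On the other hand, the lemma makes no reference to doubling. It would be interesting to combine it with distance sparsifiers for planar and minor-free graphs.

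\end{document}
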